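\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Explicit sharbly cycles in all degrees]
{Explicit sharbly cycles in all degrees for $\SL_n(\Z)$, and a freeness theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

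\begin{abstract}
Let $St$ be the Steinberg module of $\SL_n(\Q)$ with real coefficients. Ash, Gunnells and McConnell constructed a sharbly cycle generating the top nonzero group $H_*(\SL_n(\Z),St)$ and detected it with a cosharbly cocycle. We construct dual families of cycles and cocycles throughout the range of degrees, indexed by words in the invariant differential forms. The cocycles are a basis of the part on which the Hecke operators act as they do on constants. This part is everything for $n\le11$, but not for $n=12$. We also prove that the whole cosharbly cohomology algebra is the free product of the algebra of words with a free algebra. It follows that the weight zero compactly supported cohomology of the moduli spaces of abelian varieties is a free associative algebra, and that the injectivity conjecture of Brown, Chan, Galatius and Payne holds.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

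The real cohomology of $\SL_n(\Z)$ is now understood at both ends of its range. In low degrees it is spanned by Borel's invariant forms \cite{Bo}. In the $n-1$ degrees ending at the virtual cohomological dimension $t=n(n-1)/2$ it vanishes, by Deng's recent proof \cite{De} of the Church--Farb--Putman conjecture. In between there are machine computations, complete for $n\le7$ \cite{EVGS}. There is also Franke's description \cite{Fr08} of the summand on which the Hecke operators have the same eigenvalues as on the constants.

Borel--Serre duality \cite{BS} identifies $H^i(\SL_n(\Z),\R)$ with $H_{t-i}(\SL_n(\Z),St)$. The latter is the homology of a complex of sharblies, so one can ask for actual cycles. Ash, Gunnells and McConnell \cite{AGM} answered this for $i=0$. They built a cycle from triangulated Voronoi cones and correction terms called flipons, showed that it is nonzero by means of a volume cocycle, and raised the problem of the other degrees. De la Torre Dur\'an \cite{dlT} has since given a canonical top cycle in the Voronoi complex. Below the top degree, explicit cycles have come from graphs and from products \cite{Ash,AMP,BHP,PW}.

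Let $\chi$ be the trivial character or the sign of the determinant, and put $\kappa=1$ or $2$ accordingly. Let $A_n^m$ be the dual of $H_{m-n}(\GL_n(\Z),St\otimes\chi)$. We call $n$ the \emph{rank} and $m$ the \emph{degree}. The two choices of $\chi$ together account for the Steinberg homology of $\SL_n(\Z)$. The sum $A=\bigoplus A_n^m$ is a Hopf algebra, by \cite{AMP} and, for $\chi=1$, \cite{BCGP}. The two constructions agree \cite{PP}.

For a nonempty finite set $S$ of odd integers $\ge3$, let $n(S)$ be the least multiple of $\kappa$ that is at least $\max S$. Introduce a \emph{letter} $\alpha_S$ of rank $n(S)$ and degree
\[
1+\sum_{k\in S}(2k-1)+(\kappa-1)\,n(S),
\]
and one more letter $\eps$ of rank $\kappa$ and degree $2\kappa-1$. A \emph{word} is an expression $\alpha_{S_1}\cdots\alpha_{S_r}$ or $\eps\alpha_{S_1}\cdots\alpha_{S_r}$ with $r\ge0$. Ranks and degrees add. Let $V$ be the span of the $\alpha_S$ and $\R\langle V\rangle$ the free associative algebra on $V$.

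\begin{theorem}\label{main}
Let $w$ be a word of rank $n\ge1$ and degree $m$. Formula \eqref{zw} defines a sharbly cycle $z_w$ for $H_{m-n}(\GL_n(\Z),St\otimes\chi)$, and formula \eqref{muw} defines a cosharbly cocycle $\mu_w$. For words of the same rank and degree, $\mu_w(z_{w'})$ is $1$ if $w=w'$ and $0$ otherwise.
\end{theorem}

The class treated in \cite{AGM} is the one-letter word of top degree in rank $n$. Our formula needs no triangulations or flipons. It passes to subgroups of finite index, and a simpler version of it turns any closed form into a sharbly cycle (Theorem~\ref{allforms}). The next theorem says exactly how much of $A$ the words account for.

\begin{theorem}\label{free}\

\noindent{\rm(a)} The $\mu_w$ span a subalgebra $\Lambda[\eps]\otimes\R\langle V\rangle$ of $A$. There is a bigraded subspace $N=\bigoplus N_n$ of $A$ such that $A$ is the free product
\[
A=\bigl(\Lambda[\eps]\otimes\R\langle V\rangle\bigr)*\R\langle N\rangle .
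\]
{\rm(b)} The $\mu_w$ of rank $n$ are a basis of the simultaneous generalized eigenspace in $A_n$ on which all the normalized Hecke operators have eigenvalue $1$.

\noindent{\rm(c)} $N_n=0$ for $n\le11$, and $N_{12}\ne0$. So the $z_w$, for both $\chi$, give a basis of $H_*(\SL_n(\Z),St)$ for $n\le11$, and do not for $n=12$.
\end{theorem}

Let $\mathcal A_g$ be the moduli space of principally polarized abelian varieties. Brown, Chan, Galatius and Payne showed that $\mathcal W=\bigoplus_gW_0H_c^*(\mathcal A_g,\Q)$ is a Hopf subalgebra of $A$ for $\chi=1$. They conjectured \cite[\S1]{BCGP} that $\R\langle V\rangle$ injects into $\mathcal W\otimes\R$, and proved this for the subalgebra generated by $\alpha_{\{3\}},\alpha_{\{5\}},\dots,\alpha_{\{23\}}$. Brown--Panzer--Portner \cite{BPP} extended this to all letters with $|S|=1$, and Patzt--Willwacher \cite{PW} obtained an essentially equivalent result. These letters generate only classes with $m=2n$.

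\begin{corollary}\label{Ag}
The algebra $\mathcal W$ is a free associative algebra, and the classes of all the letters $\alpha_S$ are part of a free generating set of $\mathcal W\otimes\R$. In particular the conjecture of \cite{BCGP} is true.
\end{corollary}

Several ingredients are due to others. The one-letter cocycles, and the idea of extending them to a blown-up simplex and applying Stokes' theorem, are Brown's \cite{Br}. For $\chi\neq1$ the forms are those of Brown--Hu--Panzer \cite{BHP}. The product of cosharblies is Ash's \cite{Ash,AMP}. Our complex $C$ is a version of Franke's complex of compact duals, and the \emph{dimension} of the eigenspace in (b) can be obtained from \cite{Fr08}. The restriction on cuspidal supports used in (c) is already exploited in \cite{GG,De}. A link between $A$ and the reductive Borel--Serre compactification is suggested in \cite[\S1]{BCGP}, on the basis of work of Jansen and Yuan. What is new here is the cycles, their duality with the cocycles, and the multiplicative structure.

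The cycles come from averages over horospheres, which converge by mixing. Freeness comes from letting the prime in a Hecke operator tend to infinity and applying a theorem of Zucker. The coefficients of $z_w$ are real numbers given by integrals, and we do not obtain closed rational formulas for them. We identify $N$ inside the cohomology of the reductive Borel--Serre compactification, but we do not compute it for $n\ge12$.

\section{The Steinberg module and the sharbly resolution}\label{sharb}

Put $\Gamma_n=\GL_n(\Z)$. The Steinberg module $St$ is the reduced homology in degree $n-2$, with real coefficients, of the Tits building of $\Q^n$.

\begin{definition}
The space of \emph{sharblies} of rank $n$ and degree $m$ is spanned over $\R$ by symbols $s=[v_1,\dots,v_m]$ with $0\ne v_i\in\Q^n$. The symbol is alternating, depends only on the lines $\Q v_i$, and is zero unless the $v_i$ span $\Q^n$. Its boundary is
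\[
\partial s=\sum_i(-1)^{i+1}[v_1,\dots,\widehat{v_i},\dots,v_m].
\]
\end{definition}

Our degree $m$ is $n$ more than the index used in \cite{AGM}. The sharblies are a resolution of $St$ \cite{LS}, \cite[Theorem~5]{AGM12}. The stabilizer in $\Gamma_n$ of a spanning set of lines is finite, so this is a projective resolution over $\R\Gamma_n$. A \emph{sharbly cycle} is a cycle in the quotient by the relations $\gamma s=\chi(\gamma)s$, $\gamma\in\Gamma_n$.

\begin{definition}
A \emph{cosharbly} is a linear functional $\mu$ on sharblies with $\mu(\gamma s)=\chi(\gamma)\mu(s)$ for $\gamma\in\Gamma_n$. The cosharblies of rank $n$ form a complex $B_n$ under $\delta\mu=\mu\circ\partial$, with cohomology $A_n$. We put $B_0=\R$ and $B=\bigoplus B_n$.
\end{definition}

Let $n=n_1+\dots+n_r$ and let $s=[v_1,\dots,v_m]$. For an ordered partition $M=(M_1,\dots,M_r)$ of $\{1,\dots,m\}$, let $F_i$ be the span of the $v_l$ with $l\in M_1\cup\dots\cup M_i$, and put $F_0=0$. Say that $M$ has \emph{type} $(n_1,\dots,n_r)$ if, for every $i$, we have $\dim F_i/F_{i-1}=n_i$ and no $v_l$ with $l\in M_i$ lies in $F_{i-1}$. Move this flag to the standard one by an element of $\SL_n(\Z)$. The images in $F_i/F_{i-1}$ of the $v_l$ with $l\in M_i$ then form a sharbly $s_i$ of rank $n_i$. The product of cosharblies $\mu_i\in B_{n_i}$ is
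\begin{equation}\label{prod}
(\mu_1\cdots\mu_r)(s)=\sum_{M\text{ of type }(n_1,\dots,n_r)}\sgn(M)\,\mu_1(s_1)\cdots\mu_r(s_r),
\end{equation}
where $\sgn(M)$ is the sign of the shuffle. This makes $B$ a differential graded algebra, dual to the coalgebra of \cite[\S2]{AMP}. (There the vectors are taken up to sign, and not up to all scalars. This changes neither the homology nor its structure.)

\begin{definition}\label{hecke}
For a prime $p$ and $0<a<n$, write $\Gamma_n\diag(I_a,pI_{n-a})\Gamma_n$ as a union of cosets $\Gamma_ng$ with $g$ upper triangular in Hermite normal form. The \emph{normalized Hecke operator} $T_{p,a}$ is the average of the pullbacks by these $g$. It acts on cosharblies and on differential forms.
\end{definition}

All but a proportion $O(1/p)$ of these $g$ have the shape $\left(\begin{smallmatrix}I_a&*\\0&pI_{n-a}\end{smallmatrix}\right)$, with $*$ arbitrary modulo $p$.

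\section{Differential forms on the symmetric space}\label{forms}

Let $X_n$ be the space of positive definite real symmetric matrices $Y$ modulo scalars, with the action $g\cdot Y=gY\,{}^tg$. A set $J\subset\{1,\dots,n-1\}$ of \emph{breaks} cuts $n$ into blocks of sizes $n_1,\dots,n_r$. We put $X_J=\prod X_{n_i}$.

Let $I_n$ be the space of forms on $X_n$ with $g^*\omega=\chi(g)\omega$ for all $g\in\GL_n(\R)$, and put $I_J=\bigotimes I_{n_i}$. These forms are closed. For odd $k\ge3$ and even $n$ set
\[
\omega_k=\tr\,(Y^{-1}dY)^{2k-1},\qquad
\Pf_n=\frac{\operatorname{Pfaffian}(dY\,Y^{-1}dY)}{\sqrt{\det Y}},
\]
and put $\Pf_n=0$ for odd $n$. Let $\omega_{S,n}$ be the product of the $\omega_k$ for $k\in S$, in increasing order, multiplied by $\Pf_n$ if $\chi\ne1$. We allow $S=\emptyset$, with $n(\emptyset)=0$. The classical description of the invariant forms (see \cite{Bo,Br,BHP}) says that $\omega_{S,n}=0$ unless $\kappa\mid n$ and $n\ge n(S)$, and that the remaining $\omega_{S,n}$ are a basis of $I_n$. On block diagonal matrices with blocks of sizes $a$ and $b$,
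\begin{equation}\label{block}
\omega_k\mapsto\omega_k\times1+1\times\omega_k,\qquad \Pf_n\mapsto\Pf_a\times\Pf_b .
\end{equation}
In particular these restrictions do not involve the relative scale of the two blocks.

Write $Y=\nu a^2\,{}^t\nu$ with $\nu$ upper unitriangular and $a$ positive diagonal, and put $\tau_j=a_{j+1}/a_j$. Allowing $\tau_j=0$ gives a manifold with corners. Its $\GL_n(\Q)$-translates are the charts of the Borel--Serre bordification $\overline X_n$, on which $\Gamma_n$ acts properly and cocompactly \cite{BS}. There is an open face $e(F)$ for each rational flag $F$. For the standard flag with breaks $J$, it is the locus where $\tau_j=0$ exactly for $j\in J$. It fibers over $X_J$, and the fibers are the orbits of the real unipotent radical $U_F$ of the stabilizer of $F$.

\begin{definition}
A smooth form on $\overline X_n$ is \emph{tame} if it is bounded in the invariant metric near every point, and every point of every $e(F)$ has a $U_F$-stable neighborhood on which the form is $U_F$-invariant. The same definition applies to $\overline X_J=\prod\overline X_{n_i}$. Let $E_J$ be the space of tame forms $\beta$ on $\overline X_J$ with $\gamma^*\beta=\chi(\gamma)\beta$ for $\gamma\in\prod\Gamma_{n_i}$. Write $E_n$ when $J=\emptyset$.
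\end{definition}

Lemmas~\ref{tame}, \ref{sheaf} and \ref{est} are proved in the Appendix.

\begin{lemma}\label{tame}
The space $E_J$ is closed under $d$, and its elements have bounded covariant derivatives of all orders. For $j\notin J$, the restriction of $\beta\in E_J$ to the face $\tau_j=0$ is the pullback of a form $\rho_j\beta\in E_{J\cup j}$. We have $I_J\subset E_J$, and on $I_J$ the map $\rho_j$ is given by \eqref{block}.
\end{lemma}

\begin{definition}
Let $\xi_1,\dots,\xi_{n-1}$ be symbols of degree $1$ that anticommute with each other and with forms of odd degree. Let $\xi_J$ be the ordered product of the $\xi_j$ with $j\in J$. Put
\[
K_n=\bigoplus_J\xi_JE_J,\qquad D=d+\sum_j\xi_j\rho_j,\qquad C_n=\bigoplus_J\xi_JI_J\subset K_n .
\]
We grade $K_n$ by total degree plus one. If $\beta=\beta_1\times\dots\times\beta_r\in E_J$, we write
\[
[\beta]=[\beta_1|\cdots|\beta_r]=\beta_1\xi_{j_1}\beta_2\cdots\xi_{j_{r-1}}\beta_r .
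\]
For general $\beta\in E_J$ we define $[\beta]$ with the same signs, one multidegree at a time.
\end{definition}

With $K_0=C_0=\R$, the product $x\cdot y=x\,\xi_a\,y$ for $x\in K_a$ makes $K=\bigoplus K_n$ a differential graded algebra. The subalgebra $C=\bigoplus C_n$ is the cobar construction of the coalgebra \eqref{block}.

An element of $K_n$ can also be viewed as a $\chi$-equivariant family of forms, indexed by all rational flags. So the Hecke operators act on the complex $K_n$. On $E_J$ the matrices of Definition~\ref{hecke} act through their diagonal blocks, and hence $T_{p,a}$ is the identity on $C_n$.

\begin{lemma}\label{sheaf}\

\noindent{\rm(a)} $H^*(E_J)=\bigotimes H^*(E_{n_i})$, and this space is finite dimensional.

\noindent{\rm(b)} The map $\beta\mapsto[\beta]$, from the forms in $E_n$ with compact support in $\Gamma_n\backslash X_n$ to $K_n$, is a quasi-isomorphism.

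\noindent{\rm(c)} Suppose that a sequence of closed forms in $E_J$ tends to $0$ in $L^2$, and that their covariant derivatives of each order $\ge0$ are uniformly bounded. Then their classes in $H^*(E_J)$ tend to $0$.
\end{lemma}

We identify letters with elements of $C$ by $\alpha_S=[\omega_{S,n(S)}]$ and $\eps=[\omega_{\emptyset,\kappa}]$. By \eqref{block} these are cocycles, and therefore so are all words.

\begin{proposition}\label{HC}
$H^*(C)=\Lambda[\eps]\otimes\R\langle V\rangle$, with the words as a basis.
\end{proposition}

\begin{proof}
Give $\omega_{S,n}$ the weight $(n-n(S))/\kappa$. Its coproduct is a signed sum of terms $\omega_{S',n'}\otimes\omega_{S'',n''}$ with $S=S'\sqcup S''$ and $n=n'+n''$. Such a term has the same total weight if $S'$ or $S''$ is empty. Otherwise it has smaller weight, since $n(S')+n(S'')>n(S)$.

Filter $C$ by weight. The associated graded coalgebra is the tensor product of two coalgebras: the dual of a polynomial ring in one variable, and the one spanned by $1$ and primitive elements $\omega_{S,n(S)}$. Their cobar constructions have cohomology $\Lambda[\eps]$ and $\R\langle V\rangle$. By the K\"unneth theorem, the words are a basis of the first page of the spectral sequence. They are cocycles in $C$, so they are a basis of $H^*(C)$.

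Finally, $D[\omega_{\emptyset,2\kappa}]=\eps^2$, and $D[\omega_{S,n(S)+\kappa}]$ is the graded commutator of $\eps$ and $\alpha_S$.
\end{proof}

\section{Construction of the sharbly cycles}\label{cycles}

We shall construct chain maps $B_n\to K_n\to C_n$ and take the transpose of their composite.

For a rational line $\ell$ with primitive vector $v$, let $q_\ell(Y)={}^tvY^{-1}v$. Fix a smooth function $\psi\colon\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[3/2,\infty)$. Put
\[
\psi_\ell=\prod_{\ell'}\psi(q_\ell/q_{\ell'}),\qquad \varphi_\ell=\psi_\ell\Big/\sum_{\ell'}\psi_{\ell'} .
\]
The $\varphi_\ell$ are a smooth, locally finite, $\Gamma_n$-equivariant partition of unity on $X_n$. On the support of $\varphi_\ell$ we have $q_\ell\le\frac32\min_{\ell'}q_{\ell'}$.

\begin{definition}
For $s=[v_1,\dots,v_m]$, with $\varphi_i=\varphi_{\Q v_i}$, the \emph{Whitney form} of $s$ is
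\[
W_s=(m-1)!\sum_i(-1)^{i+1}\varphi_i\,d\varphi_1\cdots\widehat{d\varphi_i}\cdots d\varphi_m .
\]
For a functional $\mu$ on sharblies of degree $m$, put $W(\mu)=\sum\mu(s)W_s$. The sum is over the spanning sets of $m$ lines.
\end{definition}

As for any partition of unity, $dW(\mu)=W(\delta\mu)$. On the support of $W(\mu)$ the nearly minimal vectors span $\Q^n$. By Mahler's criterion, this confines the support to a fixed set that is compact modulo $\Gamma_n$. In particular only finitely many $\Gamma_n$-orbits of spanning sets $s$ of size $m$ have $W_s\ne0$. Choose representatives $\mathcal S$ for them, and let $\Gamma_s$ be the stabilizer of the set of lines of $s$. For a cosharbly $\mu$ we get
\begin{equation}\label{Wmu}
W(\mu)=\sum_{s\in\mathcal S}\mu(s)W^s,\qquad
W^s=\frac1{|\Gamma_s|}\sum_{\gamma\in\Gamma_n}\chi(\gamma)W_{\gamma s}.
\end{equation}

Now let $J\subset J'$ and $L=J'\setminus J$, and let $n_1,\dots,n_r$ be the blocks of $J'$. The points of $X_J$ that are block diagonal for $J'$ can be written as $\diag(e^{2u_1}Y_1,\dots,e^{2u_r}Y_r)$ with $\det Y_i=1$. If $j\in L$ separates the blocks $i$ and $i+1$, put $h_j=u_{i+1}-u_i$. These coordinates identify the set of such points with $\R^L\times X_{J'}$.

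Let $P$ be the group of matrices that are block diagonal for $J$ and block upper triangular for $J'$, and whose diagonal $J'$-blocks have determinant $1$. For $x\in\xi_JE_J$ put
\[
\langle x\rangle_{J'}=\int_{P(\Z)\backslash P(\R)}(g^*x)|_{\R^L\times X_{J'}}\,dg ,
\]
where $dg$ is the invariant probability measure. This operation commutes with $d$. The result is invariant under $\prod\SL_{n_i}(\R)$ and transforms by $\chi$ under diagonal sign matrices. So it is a form on $\R^L$ with values in $\xi_JI_{J'}$.

For $R\ge1$ let $Q_R\subset\R^L$ be the orthant defined by
\[
h_j\le R\,(n_i+n_{i+1})\qquad(j\in L\text{ separating the blocks }i,\ i+1).
\]
We integrate by the rule $\int f\,dh_L\,y=(\int f)\,\xi_L\,y$ for $y\in\xi_JI_{J'}$. Terms of lower degree in the $dh_j$ integrate to zero.

\begin{definition}
For $x\in\xi_JE_J$, put
\[
Z(x)=\lim_{R\to\infty}\sum_{J'\supset J}\int_{Q_R}\langle x\rangle_{J'}\ \in C_n .
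\]
\end{definition}

\begin{lemma}\label{est}
Fix $x$. There is a constant $c>0$ such that for $j\in L$ the following estimates hold, with implied constants independent of $h$ and $R$.

\noindent{\rm(a)} $\langle x\rangle_{J'}=\langle\rho_jx\rangle_{J'}+O(e^{c(h_j+2nR)})$ on $Q_R$.

\noindent{\rm(b)} $\langle x\rangle_{J'}=\langle x\rangle_{J'\setminus j}|_{\R^L\times X_{J'}}+O(e^{-ch_j})$ for $h_j\ge0$.
\end{lemma}

In (a) the first term on the right is pulled back along the map $\R^L\to\R^{L\setminus j}$ that forgets $h_j$. In (b) it is the pullback of $\rho_j\langle x\rangle_{J'\setminus j}$ along the map $\pi_j\colon\R^L\to\R^{L\setminus j}$ that merges the two blocks adjacent to $j$.

\begin{proposition}\label{Z}
The limit exists, and $Z\colon K_n\to C_n$ is a chain map that restricts to the identity on $C_n$.
\end{proposition}

\begin{proof}
Suppose $L\neq\emptyset$, and let $f$ be the coefficient of $dh_L$ in $\langle x\rangle_{J'}$. Pullbacks from $\R^{L\setminus j}$ do not contribute to $f$. So Lemma~\ref{est} gives
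\[
f=O(e^{c(\min h_j+2nR)})\ \text{ on }Q_R,\qquad f=O(e^{-cR})\ \text{ outside }Q_R .
\]
The first bound makes the integral over $Q_R$ converge. On $Q_{R+1}\setminus Q_R$, use the first bound where $\min h_j<-(2n+1)R$ and the second elsewhere. This bounds the integral of $|f|$ there by $O(R^ne^{-cR})$, so the limit exists.

Write $Z(x)_{J'}$ for the component of $Z(x)$ in $\xi_{J'}I_{J'}$. Apply Stokes' theorem to $\langle x\rangle_{J'}$ on the box cut out of $Q_R$ by $h_j\ge-R'$ for all $j\in L$. Let $R'\to\infty$, and then let $R\to\infty$. By Lemma~\ref{est}(a), the contribution of the face $h_j=-R'$ tends to $-Z(\xi_j\rho_jx)_{J'}$.

On the opposite face we have $h_j=R(n_i+n_{i+1})$, and the merged block has scale
\[
u=\frac{n_iu_i+n_{i+1}u_{i+1}}{n_i+n_{i+1}}=u_i+Rn_{i+1}=u_{i+1}-Rn_i .
\]
Hence $\pi_j$ maps this face of $Q_R$, by a translation, exactly onto the orthant $Q_R$ for $J'\setminus j$. On this face we replace $\langle x\rangle_{J'}$ by the first term of Lemma~\ref{est}(b). The error in the integrand is $O(e^{-cR})$. By Lemma~\ref{est}(a) for $J'$ and for $J'\setminus j$, it is also $O(e^{c(h_l+O(R))})$ for each $l\in L\setminus j$. As above, its integral tends to $0$. So the contribution of this face tends to $\xi_j\rho_jZ(x)_{J'\setminus j}$.

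Summing over $j$ and $J'$ gives
\[
Z(dx)=\sum_j\xi_j\rho_jZ(x)-\sum_jZ(\xi_j\rho_jx),
\]
which says that $ZD=DZ$.

If $x\in\xi_JI_J$, then $\langle x\rangle_{J'}$ is the restriction of $x$. By \eqref{block} it involves no $dh_j$. So only $J'=J$ contributes, and $Z(x)=x$.
\end{proof}

Let $w$ be a word of rank $n$ and degree $m$. By Proposition~\ref{HC}, we can choose a linear functional $\lambda_w$ on $C_n^m$ that is $1$ on $w$ and vanishes on coboundaries and on the other words. Finding $\lambda_w$ is a finite problem in linear algebra over $\Q$ that involves only \eqref{block}. Define
\begin{equation}\label{zw}
z_w=\sum_{s\in\mathcal S}\lambda_w\bigl(Z[W^s]\bigr)\,s .
\end{equation}

\begin{theorem}\label{cyc}
$z_w$ is a sharbly cycle.
\end{theorem}

\begin{proof}
By \eqref{Wmu}, $\mu(z_w)=\lambda_w(Z[W(\mu)])$ for every cosharbly $\mu$ of degree $m$. If $\mu$ has degree $m-1$, it follows that
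\[
\mu(\partial z_w)=\lambda_w(Z[dW(\mu)])=\lambda_w(DZ[W(\mu)])=0 .
\]
Cosharblies separate the coinvariants, so $\partial z_w=0$.
\end{proof}

\section{Construction of the cosharbly cocycles}\label{cocycles}

Let $\Delta^M$ be the open simplex with vertex set $M$, oriented by the order of $M$. For $s=[v_1,\dots,v_m]$ with spanning vectors, map $\Delta^{\{1,\dots,m\}}$ to $X_n$ by
\[
x\mapsto Y=\sum_lx_l\,v_l\,{}^tv_l .
\]
Write $\int_s\beta$ for the integral of the pullback of $\beta$, taken to be $0$ unless $\beta$ has degree $m-1$.

Cut the simplex into $m!$ sectors according to the order of the $x_l$. On the sector $x_1\ge\dots\ge x_m$ use the coordinates $y_l=(x_{l+1}/x_l)^{1/2}\in(0,1]$, and do likewise on the others. The next lemma is a form of a result of Brown \cite{Br}.

\begin{lemma}\label{ext}
On each sector the map extends to a smooth map $[0,1]^{m-1}\to\overline X_n$.
\end{lemma}

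\begin{proof}
Let $b_j$ be the least index such that $v_1,\dots,v_{b_j}$ span a space of dimension $j$. Using $\GL_n(\Q)$, we may assume that $v_{b_j}=e_j$. Put $x_*=\diag(x_{b_1},\dots,x_{b_n})$.

Row $j$ of $Y$ involves only the $x_l$ with $l\ge b_j$. So the entries of $Y'=x_*^{-1}Y$ are polynomials in $y$. The principal minors of $Y'$ are those of $x_*^{-1/2}Yx_*^{-1/2}\ge I$, so they are at least $1$. Hence $Y'=\nu'a'\nu''$, with factors that are upper unitriangular, positive diagonal and lower unitriangular, and that are smooth on the closed cube.

Comparing this with $Y=\nu a^2\,{}^t\nu$ gives $\nu={}^t\nu''$ and $a^2=x_*a'$. Thus $\nu$ is smooth, and $\tau_j$ is $y_{b_j}\cdots y_{b_{j+1}-1}$ times a positive smooth function.
\end{proof}

In particular $\int_s\beta$ converges for tame $\beta$. For $\beta\in E_J$, where $J$ has blocks $n_1,\dots,n_r$, define a cosharbly by
\[
\iota[\beta](s)=\sum_{M\text{ of type }(n_1,\dots,n_r)}\sgn(M)\int_{s_1\times\dots\times s_r}\beta .
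\]

\begin{proposition}\label{iota}
$\iota\colon K\to B$ is a Hecke-equivariant map of differential graded algebras.
\end{proposition}

\begin{proof}
The map is multiplicative by \eqref{prod} and Fubini's theorem. When elements of $K_n$ are viewed as families indexed by flags, the formula for $\iota$ commutes with $\GL_n(\Q)$. This gives Hecke equivariance.

Let $\beta\in E_n$ and apply Stokes' theorem on the cubes of Lemma~\ref{ext}. The faces $y_l=1$ cancel in pairs. The faces $y_l=0$ assemble into products $\Delta^{M_1}\times\Delta^{M_2}$, one for each ordered partition into two nonempty sets. On such a product the $x_l$ with $l\in M_1$ are infinitely larger than the rest.

We compute the orientation in the coordinates $\log x_l$. Let $\mathbf 1_M$ be the indicator vector of $M$, let $\mathbf 1$ be that of the whole set, and let $o_i$ be an oriented frame of $\Delta^{M_i}$. The standard orientation of $\R^m$ is
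\[
\sgn(M)\,(\mathbf 1_{M_1},o_1,\mathbf 1_{M_2},o_2)=\sgn(M)(-1)^{|M_1|}\,(\mathbf 1,\mathbf 1_{M_1},o_1,o_2),
\]
and $\mathbf 1_{M_1}$ points outward. So the product occurs in the boundary with the sign $\sgn(M)(-1)^{|M_1|}$.

Suppose first that the vectors indexed by $M_1$ span $\Q^n$. Then the map on this face factors through $\Delta^{M_1}$, so the face contributes only if $|M_2|=1$. These faces give $\iota[\beta](\partial s)$.

Otherwise they span a proper subspace $F_1$, and the face maps into $e(F_1)$. We may take $F_1=\Q^j$. The projection to $X_j\times X_{n-j}$ is the limit of the pair formed by the Schur complement and the lower right block of $Y$. This limit is
\[
\Bigl(\sum_{l\in M_1}x_l\,v_l\,{}^tv_l,\ \sum_{l\in M_2}x_l\,\bar v_l\,{}^t\bar v_l\Bigr),\qquad \bar v_l=v_l\bmod F_1 .
\]
If some $\bar v_l$ with $l\in M_2$ is $0$, this map factors through a simplex of lower dimension, and the integral vanishes. If not, the integral is $\int_{s_1\times s_2}\rho_j\beta$.

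Now $\xi_j(\beta'\times\beta'')=(-1)^{\deg\beta'}[\beta'|\beta'']$, and only the terms with $\deg\beta'=|M_1|-1$ contribute. So Stokes' theorem reads
\[
\iota[d\beta]=\delta\iota[\beta]-\sum_j\iota(\xi_j\rho_j\beta),
\]
that is, $\iota D[\beta]=\delta\iota[\beta]$.

For $\beta\in E_J$, apply this identity in each variable after integrating out the others. The terms combine as required, because $D$ and $\delta$ obey the same Leibniz rule.
\end{proof}

For a word $w=[\eta_1|\cdots|\eta_r]$ whose letters have ranks $n_1,\dots,n_r$, we define $\mu_w=\iota(w)$. Explicitly,
\begin{equation}\label{muw}
\mu_w(s)=\sum_{M\text{ of type }(n_1,\dots,n_r)}\sgn(M)\int_{s_1}\eta_1\cdots\int_{s_r}\eta_r .
\end{equation}
It is a cocycle by Proposition~\ref{iota}.

\begin{proposition}\label{inverse}
The maps $\mu\mapsto[W(\mu)]$ and $\iota$ induce inverse isomorphisms between $A_n$ and $H^*(K_n)$.
\end{proposition}

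\begin{proof}
The composite $\mu\mapsto\iota[W(\mu)]$ is the transpose of the map
\[
s\mapsto\sum_{s'}\Bigl(\int_sW_{s'}\Bigr)s' .
\]
The sum is finite, because the closed cubes are compact and the supports of the $W_{s'}$ are locally finite in $\overline X_n$. These supports avoid the boundary. So the Stokes formula above shows that this is a $\Gamma_n$-equivariant chain map from the sharbly resolution to itself.

Take $s=[e_1,\dots,e_n]$, so that $Y=\diag(x)$. Every line other than the axes has $q_\ell\ge2\min q$. Hence only the functions $\varphi_{\Q e_i}$ are nonzero on this simplex, and $\psi_{\Q e_i}=\prod_j\psi(x_j/x_i)$. They define a smooth map from the closed simplex to itself that preserves each face, and so has degree $1$. Thus $\int_sW_s=1$, and our chain map fixes $s$.

The $\Gamma_n$-translates of $s$ generate $St$ \cite{AR}. The chain map therefore induces the identity on $St$. Since the resolution is projective, it is equivariantly homotopic to the identity.

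Consequently, for every subgroup $G$ of finite index in $\SL_n(\Z)$, the map $W$ is injective from $H_{m-n}(G,St)^\vee$ to $H_c^{m-1}(G\backslash X_n,\R)$. By Borel--Serre and Poincar\'e duality, both spaces have the dimension of $H^{t-m+n}(G,\R)$. So $W$ is an isomorphism. Take $G=\SL_n(\Z)$, pass to the $\chi$-eigenspace, and apply Lemma~\ref{sheaf}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Only the pairing remains to be computed. By Proposition~\ref{inverse}, $[W(\mu_w)]=w+Dx$ for some $x\in K_n$. By Proposition~\ref{Z},
\[
\mu_w(z_{w'})=\lambda_{w'}\bigl(Z[W(\mu_w)]\bigr)=\lambda_{w'}\bigl(w+DZ(x)\bigr)=\lambda_{w'}(w).\qedhere
\]
\end{proof}

Let $G$ have finite index in $\SL_n(\Z)$. The chains
\[
[\Gamma_n:G]^{-1}\sum_{\gamma\in G\backslash\Gamma_n}\chi(\gamma)\,\gamma z_w
\]
are cycles for $H_*(G,St)$. They are dual to the $\mu_w$ for the two characters $\chi$ taken together. The proof of Proposition~\ref{inverse} also gives the following explicit form of Borel--Serre duality.

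\begin{theorem}\label{allforms}
Let $G$ have finite index in $\SL_n(\Z)$, and let $\eta$ be a closed $G$-invariant $i$-form on $X_n$. Then
\[
z_G(\eta)=\sum_s\frac1{|G_s|}\Bigl(\int_{X_n}W_s\wedge\eta\Bigr)s ,
\]
summed over the $G$-orbits of spanning sets of $n+t-i$ lines, is a finite sharbly cycle for $G$. The map $\eta\mapsto z_G(\eta)$ induces an isomorphism $H^i(G,\R)\to H_{t-i}(G,St)$.
\end{theorem}

\begin{proof}
For every $G$-invariant functional $\mu$, unfolding gives
\[
\mu(z_G(\eta))=|G\cap\{\pm1\}|^{-1}\int_{G\backslash X_n}W(\mu)\wedge\eta .
\]
So the map is, up to a constant, Poincar\'e duality followed by the transpose of the isomorphism $W$.
\end{proof}

\section{Hecke operators and freeness}\label{freeness}

Let $\Pi\colon E_n\to I_n$ be the average over $\SL_n(\Z)\backslash\SL_n(\R)$. It kills exact forms, it is the identity on $I_n$, and $\Pi T_{p,a}=\Pi$. So there is a Hecke-stable decomposition
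\[
H^*(E_n)=I_n\oplus N_n,\qquad N_n=\ker\Pi .
\]

\begin{lemma}\label{limit}
As $p\to\infty$, the operator $T_{p,a}$ on $H^*(E_J)=\bigotimes H^*(E_{n_i})$ converges. If $a\in J$, the limit is the identity. Otherwise the limit is $\Pi$ on the factor whose block contains $a$ and $a+1$, and the identity on the other factors.
\end{lemma}

\begin{proof}
Let $\beta=\beta_1\times\dots\times\beta_r$ with each $\beta_i$ closed. The forms $T_{p,a}\beta$ are averages of translates of $\beta$ by isometries, so their derivatives are bounded independently of $p$. By Lemma~\ref{sheaf}(c), it suffices to find their limit in $L^2$.

Up to a uniform error $O(1/p)$, we may average only over the matrices $\left(\begin{smallmatrix}I_a&*\\0&pI_{n-a}\end{smallmatrix}\right)$. If $a\in J$, all their diagonal blocks are scalar and act trivially. Otherwise just one diagonal block, say the $i$th, is not scalar, and it runs uniformly over matrices of the same shape. In that case $T_{p,a}\beta$ differs by $O(1/p)$ from $\beta_1\times\dots\times T_{p,a'}\beta_i\times\dots\times\beta_r$, for a fixed $a'$ with $0<a'<n_i$.

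Hecke equidistribution \cite{COU} says that $T_{p,a'}f\to\int f$ in $L^2$ for every $f\in L^2(\SL_{n_i}(\Z)\backslash\SL_{n_i}(\R))$. Applied to the components of $\beta_i$, it gives $T_{p,a'}\beta_i\to\Pi\beta_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{free}]
(a) Let $K_n'\subset K_n$ be the subcomplex where $J\ne\emptyset$. The quotient is $E_n$, so there is a Hecke-equivariant exact sequence
\[
H^*(K_n)\to H^*(E_n)\to H^*(K_n') .
\]
Put $\Theta_p=\prod_a(1-T_{p,a})$. By Lemma~\ref{limit}, $\Theta_p$ tends to the identity on $N_n$, and to $0$ on $H^*(E_J)$ for $J\ne\emptyset$. Filtering by $|J|$ shows that every eigenvalue on $H^*(K_n')$ occurs on one of the latter spaces. So for large $p$, the operator $\Theta_p$ has no eigenvalue common to $N_n$ and $H^*(K'_n)$. Hence $N_n$ maps to zero in $H^*(K'_n)$, and a basis of $N_n$ lifts to cocycles of $K_n$.

We regard $N=\bigoplus N_n$ as the span of these cocycles. We obtain a map of differential graded algebras
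\[
\Phi\colon C*\R\langle N\rangle\to K .
\]
Filter the target by the number of blocks. Filter the source by the number of factors from $\bigoplus(I_n\oplus N_n)$. Both filtrations are finite in each rank. On the associated graded complexes, $\Phi$ is the sum of the maps $\bigotimes(I_{n_i}\oplus N_{n_i})\to E_J$, with zero differential on the source. These are quasi-isomorphisms by Lemma~\ref{sheaf}(a). So $\Phi$ is a quasi-isomorphism.

As a complex, the source of $\Phi$ is $\bigoplus_kC\otimes(N\otimes C)^{\otimes k}$. Its cohomology is therefore $H^*(C)*\R\langle N\rangle$. Now apply Propositions~\ref{HC}, \ref{iota} and \ref{inverse}.

(b) The $T_{p,a}$ act as the identity on $C_n$. By Lemma~\ref{limit}, $\prod_aT_{p,a}$ tends to $\Pi\otimes\dots\otimes\Pi$ on $H^*(E_J)$, and hence to $0$ on $H^*(E_J/I_J)$. So for large $p$ it does not have the eigenvalue $1$ on $H^*(K_n/C_n)$. Since $H^*(C_n)$ injects into $H^*(K_n)$, it is the whole simultaneous generalized eigenspace.

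(c) By \cite{Fr98,FS}, every system of Hecke eigenvalues in $H^*(\SL_n(\Z),\mathbb C)$ belongs to a representation induced from $\pi_1\otimes\dots\otimes\pi_r$. Here the $\pi_i$ are cuspidal automorphic representations of general linear groups, unramified at all primes. The union of their infinitesimal characters is $\{\frac{n-1}2,\frac{n-3}2,\dots,\frac{1-n}2\}$.

Up to twist, each $\pi_i$ is thus algebraic of motivic weight at most $n-1$. The only cuspidal algebraic representation of any $\mathrm{PGL}_k$ of level one and motivic weight less than $11$ is the trivial representation of $\mathrm{PGL}_1$ \cite[Theorem~F]{CL}. So for $n\le11$ the $\pi_i$ are the characters $|\cdot|^{(n+1)/2-i}$ in some order, and the eigenvalues are those of the constants. By Poincar\'e duality the same holds on $A_n$. Now (a) and (b) give $N_n=0$.

In every rank larger than $n(\{3\})$, the letters $\alpha_S$ pair off by adding or removing $3\in S$, and this changes the parity of the degree. Hence
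\[
\sum_w(-1)^{\deg w}z^{\operatorname{rank}w}=\frac{1-z}{1-z^3}\quad(\chi=1),\qquad \frac{1-z^2}{1-z^4}\quad(\chi\ne1).
\]
In both cases the coefficient of $z^{12}$ is $1$. But for $n>10$ the Euler characteristic of the cohomology of $\GL_n(\Z)$, with any finite-dimensional rational coefficients, is zero \cite{Ho}. So the words do not span $A_{12}$, and $N_{12}\ne0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Ag}]
Take $\chi=1$, and let $e$ be the sharbly $[1]$ of rank one. By \cite{BCGP} and \cite[Theorem~1.1]{PP}, $\mathcal W$ is dual to the quotient of the sharbly Hopf algebra by the ideal $(e)$. The product of sharblies here is block sum. So $\mathcal W\otimes\R$ is the kernel of the operator $\theta$ on $A$ given by $(\theta\mu)(s)=\mu(e\cdot s)$. The class that \cite{BCGP} attaches to $\alpha_S$ is Brown's. It is given by integrating $\omega_{S,n(S)}$, so it is $\mu_{\alpha_S}$ up to normalization.

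By \eqref{prod}, $\theta$ is an odd derivation with $\theta^2=0$ and $\theta\eps=1$. The simplex of $e\cdot s$ consists of block diagonal matrices, on which $\omega_{S,n(S)}$ vanishes. So $\theta V=0$.

Replace each $x\in N$ by $\theta(\eps x)=x-\eps\,\theta x$. This changes $x$ by a decomposable element, so Theorem~\ref{free}(a) still holds, and now $\theta N=0$. It follows that $\theta$ also kills the graded commutators $[\eps,N]$.

Let $\mathcal F$ be the free algebra on $V\oplus N\oplus N'$, where $N'$ is a copy of $N$ shifted by the rank and degree of $\eps$. It has an odd derivation of square zero that maps $N$ identically to $N'$ and kills $V$ and $N'$. Adjoin an element $\eps$ of square zero whose graded commutator acts as this derivation. The resulting algebra $\mathcal F\oplus\eps\mathcal F$ has the presentation of $A$ given in Theorem~\ref{free}(a). So $A=\mathcal F\oplus\eps\mathcal F$.

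Since $\theta\mathcal F=0$ and $\theta(\eps f)=f$ for $f\in\mathcal F$, we get
\[
\mathcal W\otimes\R=\mathcal F=\R\bigl\langle V\oplus N\oplus[\eps,N]\bigr\rangle .
\]
A connected graded algebra is free if and only if its $\operatorname{Tor}_2$ vanishes. Hence $\mathcal W$ is also free over $\Q$.
\end{proof}

\section{Examples}\label{examples}

Let $n\ge3$, let $S$ consist of all the odd integers from $3$ to $n$, and take $\chi\ne1$ exactly when $n$ is even. Then $\omega_{S,n}$ is a volume form, so $\mu_{\alpha_S}$ is a multiple of the cocycle of \cite{AGM}. For $n=2$ the same holds for the letter $\eps$. In this degree only $J'=\emptyset$ contributes to $Z$. The cycle is a multiple of
\[
z_G(1)=\sum_s\frac1{|G_s|}\Bigl(\int_{X_n}W_s\Bigr)s,\qquad G=\SL_n(\Z).
\]

The first words whose order matters are $\alpha_{\{3\}}\alpha_{\{5\}}$ and $\alpha_{\{5\}}\alpha_{\{3\}}$, for $\chi=1$, in rank $8$ and degree $16$. For the first of these we may take $\lambda_w$ to be the sum of the coefficients of
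\[
[\omega_{\{3\},3}\,|\,\omega_{\{5\},5}]\quad\text{and}\quad[\omega_{\emptyset,3}\,|\,\omega_{\{3,5\},5}] .
\]
So only $J'=\{3\}$ is needed in \eqref{zw}.

For $\chi=1$ the words are counted by the series $(1-2z^2)/(1-z-z^2)$. So the number of words of rank $n\ge2$ is the Fibonacci number $F_{n-2}$.

A word of rank $n$ and degree $m$ contributes to $H^i(\SL_n(\Z),\R)$ with $i=n(n+1)/2-m$. For $n\le7$ this reproduces the known groups \cite{EVGS}. For $8\le n\le11$ the degrees $i$ are as follows, with exponents denoting multiplicities.
\[
\begin{array}{r|l}
8&0,\ 5,\ 7,\ 9,\ 12^2,\ 14,\ 15^2,\ 16^2,\ 17,\ 20^2,\ 21\\
9&0,\ 5,\ 9,\ 13,\ 14,\ 18,\ 22,\ 23^2,\ 27^2,\ 28^2\\
10&0,\ 5,\ 9^2,\ 13,\ 14^2,\ 16,\ 18^2,\ 21^3,\ 22^2,\ 23,\ 24^2,\\
&25^2,\ 26^2,\ 27^2,\ 29^2,\ 30^5,\ 31,\ 32,\ 35^3,\ 36^2\\
11&0,\ 5,\ 9,\ 13,\ 14,\ 17,\ 18,\ 22^2,\ 26,\ 27,\ 30,\ 31^3,\\
&35^2,\ 36^2,\ 39^4,\ 40^4,\ 44^4,\ 45^3
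\end{array}
\]
The Euler characteristics are $1,-1,2,0$. A remark in \cite[\S1]{BCGP} reports a mismatch of Euler characteristics from rank $9$ on. Evaluating the sum over torsion classes in \cite{Ho} gives these same four values, however.

\begin{remark}
Deng's theorem \cite{De} says that $A_n^m=0$ for $m<2n-1$. If $0\ne x\in N_n$ has degree $m$, then $\eps x\eps\ne0$ by Theorem~\ref{free}(a). It follows that $m\ge2n+1$. It is asked in \cite[\S1]{BCGP} whether the $\alpha_S$ with $|S|=1$ generate all of $\bigoplus_gW_0H_c^{2g}(\mathcal A_g,\R)$. By the proof of Corollary~\ref{Ag}, this holds if and only if, for $\chi=1$, no $N_n$ has an element of degree $2n+1$. We have not decided this.
\end{remark}

\section{Appendix: tame forms and horospherical averages}\label{app}

We write the proofs for $J=\emptyset$. For general $J$ they are the same, with a product of charts.

\begin{proof}[Proof of Lemma~\ref{tame}]
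The forms $d\tau_j/\tau_j$ and
\[
\theta_{ik}=\tau_i\cdots\tau_{k-1}\,(\nu^{-1}d\nu)_{ik}\qquad(i<k)
\]
are a coframe on $X_n$ that is invariant under the connected upper triangular group. So the metric and its connection have constant coefficients in this coframe. By Taylor's formula, a smooth form on the chart is locally bounded if and only if its coefficients in the coframe extend smoothly to the chart.

Near a point of $e(F)$, the coefficients of a tame form are $U_F$-invariant. They are therefore killed by the frame vector fields belonging to the roots of $U_F$. The other frame fields are smooth there. So all iterated frame derivatives of the coefficients are smooth on the chart. Hence $d\beta$ is tame, and cocompactness gives the bounds on derivatives.

Call $\theta_{ik}$ \emph{crossing} if $i\le j<k$. On the face $\tau_j=0$, all terms containing $d\tau_j/\tau_j$ or a crossing form pull back to zero. The remaining terms have coefficients invariant under the unipotent radical for the break $j$. They descend to the tame form $\rho_j\beta$.

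An invariant form has constant coefficients. One of its terms can fail to be smooth only if, for some $j$, it contains $d\tau_j/\tau_j$ and no crossing form. Such a term would appear in the restriction to block diagonal matrices, and \eqref{block} excludes this. So invariant forms are tame, and $\rho_j$ acts on them as stated.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{sheaf}]
We work with a neat normal subgroup $\Gamma'$ of finite index in $\Gamma_n$, and take $\chi$-isotypic parts at the end. The reductive Borel--Serre compactification $\widehat X$ of $\Gamma'\backslash X_n$ is obtained from $\Gamma'\backslash\overline X_n$ by collapsing the $U_F$-orbits in each $e(F)$. A point of the stratum of $F$ has a basis of neighborhoods with preimages
\[
(\Gamma'\cap U_F)\backslash U_F\times\text{ball}\times[0,\epsilon)^{r-1}.
\]
Bump functions of the last two factors are tame. So tame forms make up a complex of fine sheaves on $\widehat X$.

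Scaling the last $r-1$ coordinates by $\sigma\in[0,1]$ is a homotopy from the identity to the projection onto the face. Let $v=\sum\tau_j\partial/\partial\tau_j$ be its vector field. Each term of the contraction $i_v\beta$ contains a form $\theta_{ik}$ belonging to $U_F$, or has a coefficient that vanishes on the face. So the coefficients of its pullback under the scaling are smooth and divisible by $\sigma$. Hence the usual homotopy operator preserves tameness.

It follows that the stalk has the cohomology of the ball. Thus the tame forms resolve the constant sheaf $\R$ on $\widehat X$. Part (a) is now the K\"unneth theorem.

For (b), the complex $K_n$ comes from the sections of a complex of fine sheaves, with one summand for each closed stratum of $\widehat X$. At a point whose flag has a nonempty set of breaks, the stalk is quasi-isomorphic to the augmented cochain complex of the simplex on that set. This is acyclic. In the interior the sheaves form the de Rham complex. So the inclusion of the de Rham complex extended by zero is a quasi-isomorphism of complexes of soft sheaves. This proves (b).

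For (c) we use Zucker's theorem \cite[Theorem~3.1.10]{Zu}. It says that for $q$ finite and sufficiently large, the smooth forms $\beta$ with $\beta$ and $d\beta$ locally $L^q$ make up a fine resolution of the constant sheaf on $\widehat X$. So the inclusion of the tame forms in the global $L^q$ complex is a quasi-isomorphism.

Give the $L^q$ complex the Fr\'echet topology defined by the $L^q$ norms of $\beta$ and $d\beta$ together with $C^\infty$ convergence on compact sets. Its cohomology is finite dimensional. By the open mapping theorem the exact forms are closed, so the map from closed forms to cohomology is continuous. A sequence as in (c) tends to $0$ in this topology, by interpolation and the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{est}]
Let $x=[\beta]$, and let $\widetilde\beta(g)$ be the value of $g^*\beta$ at the identity matrix. The function $\widetilde\beta$ is bounded, and so are its derivatives. Put $a=\diag(e^{u_1}I,\dots,e^{u_r}I)$. The coefficients of $\langle x\rangle_{J'}$ at $h$ are the block diagonal components of
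\[
\int_{P(\Z)\backslash P(\R)}\widetilde\beta(ga)\,dg .
\]
Write $|g|=\|g\|\,\|g^{-1}\|$. By reduction theory, $P(\Z)\backslash P(\R)$ has a fundamental set on which $|g|^{c_0}$ is integrable for some $c_0>0$.

(a) Let $b$ be block upper triangular, with diagonal blocks $b'$ and $b''$ of sizes $j$ and $n-j$. Put $\sigma=\|b'^{-1}\|\,\|b''\|$. We claim that the components of $\widetilde\beta(b)$ along these two diagonal blocks differ from those of $\widetilde{\rho_j\beta}(b',b'')$ by $O(\min(1,\sigma))$. Since $\beta$ is bounded, we may assume that $\sigma\le1$.

Multiply $b$ on the left by an integral block triangular matrix, so that both diagonal blocks are Siegel reduced and the unipotent coordinate $\nu$ is bounded. Let $a_1,\dots,a_n$ be the resulting diagonal coordinates. Then $a_j$ is the length of a nonzero integral combination of the rows of $b'$. Likewise $1/a_{j+1}$ is the length of a nonzero integral combination of the columns of $b''^{-1}$. Hence $\tau_j\le\sigma$, and the point lies in a fixed compact part of the chart.

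There the coefficients of $\beta$ are smooth, so they differ by $O(\tau_j)$ from their values at $\tau_j=0$. At $\tau_j=0$, a coefficient without crossing forms vanishes if its term contains $d\tau_j/\tau_j$. The other coefficients without crossing forms are those of $\rho_j\beta$. This proves the claim.

For $b=ga$ and $h\in Q_R$ we have $\sigma\le|g|\,e^{h_j+2nR}$. Use $\min(1,\sigma)\le\sigma^c$ with $c\le\min(1,c_0)$, and integrate over $g$.

(b) Let $k=n_i+n_{i+1}$ be the size of the merged block. Write $a=b_ha'$, where $a'$ commutes with the copy of $\SL_k(\R)$ in that block, and
\[
b_h=\diag\bigl(e^{-n_{i+1}h_j/k}I_{n_i},\ e^{n_ih_j/k}I_{n_{i+1}}\bigr)\in\SL_k(\R).
\]
Let $P_0$ be the normal subgroup of $P$ whose $k\times k$ diagonal block is the identity. Put
\[
f(y)=\int_{P_0(\Z)\backslash P_0(\R)}\widetilde\beta(g\,y\,a')\,dg\qquad(y\in\SL_k(\R)).
\]
This is a function on $\SL_k(\Z)\backslash\SL_k(\R)$ whose derivatives are bounded independently of $a'$. Let $P_1\subset\SL_k$ be the image of $P$, and let $m_1$ be the invariant probability measure on $P_1(\Z)\backslash P_1(\R)$. We must show that
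\[
\int f(yb_h)\,dm_1(y)=\int f+O(e^{-ch_j}).
\]

We use Margulis' thickening argument. Exponential mixing \cite[\S2.4]{KM} gives a constant $c_1>0$ and an $L^2$ Sobolev norm $\|\cdot\|_*$ such that
\[
\int f(yb_h)\phi(y)\,dy=\int f\int\phi+O\bigl(e^{-c_1h_j}\|f\|_*\|\phi\|_*\bigr).
\]
Let $0<\epsilon<1$. Restrict $m_1$ to the part of the fundamental set where $|y|\le1/\epsilon$. This discards mass $O(\epsilon^{c_0})$. Let $\phi$ be the right convolution of the restricted measure with a standard smooth probability density supported in the $\epsilon$-ball of $\SL_k(\R)$. The number of integral matrices of norm at most $\varrho$ is polynomial in $\varrho$. Hence $\|\phi\|_*=O(\epsilon^{-c_2})$ for some $c_2$.

Every element of the $\epsilon$-ball is a product $g_1g_2$. Here $g_1\in P_1(\R)$, and $g_2$ is block lower triangular with scalar diagonal blocks and is within $O(\epsilon)$ of the identity. Right translation by $g_1$ preserves $m_1$. Since $h_j\ge0$, the element $b_h^{-1}g_2b_h$ is still within $O(\epsilon)$ of the identity. Therefore
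\[
\int f(yb_h)\phi(y)\,dy=\int f(yb_h)\,dm_1(y)+O(\epsilon+\epsilon^{c_0}).
\]
Taking $\epsilon=e^{-c_1h_j/(2c_2)}$ completes the proof.
\end{proof}

\end{document}
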